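\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\1{{\bf 1}}
\def\CC{\mathcal C}
\def\Quad{\mathcal Q}
\def\M{\mathsf M}
\def\G{\mathcal G}
\def\Y{\mathcal Y}
\def\HH{\mathcal H}
\def\PP{\mathcal P}
\def\AA{\mathcal A}
\def\h{\mathfrak h}
\def\eps{\varepsilon}
\def\Var{\mathrm{Var}}
\def\Ent{\mathrm{Ent}}

\title{The exact order of exit time tails for crossings in dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical dynamical site percolation on the triangular lattice of mesh $1/n$, on the time scale at which macroscopic crossings change. We show that a quad $\Quad$ is crossed at all times in $[0,t]$ with probability
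$$\exp\Big(-\Theta(1)\,\M(\Quad)\,\big(t^{2/3}+t\,n^{-1/4}\big)\,\big(\log\min\{t,n\}\big)^{3/2}\Big)$$
for large $t$ and $n$. Here $\M(\Quad)$ is the $3/2$-capacity between the top and the bottom of $\Quad$, and the implicit constants are universal. In the scaling limit, this answers a question of Hammond, Mossel and Pete.

We also find the order of the large deviation cost of crossing at all but a small fraction of the times, and the order of the principal Dirichlet eigenvalue of the crossing event.
\end{abstract}

\section{Introduction}

This paper is about how long a crossing can survive in {\bf critical dynamical percolation}. Each site of the triangular lattice of mesh $1/n$ is resampled by a fair coin at the rings of its own Poisson clock. We write $\P$ for the law of the stationary process $(\omega_s)$. The clocks have rate $n^{-3/4}$. By \cite{DGLZ}, this is comparable to the reciprocal of the expected number of pivotal sites for crossing the unit square. On this time scale the process has a scaling limit \cite{GPS18}.

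Garban, Pete and Schramm \cite{GPS10} proved that the crossing events of a square at times $0$ and $t$ have covariance of order $t^{-2/3}$. Hammond, Mossel and Pete \cite{HMP} found a general way to turn such pairwise decorrelation into a bound on exit times. They deduced that the probability of having a crossing throughout $[0,t]$ is at least $e^{-Ct}$, and at most $C_Kt^{-K}$ for every $K$. They asked for the true decay, expecting a stretched exponential \cite[Question 4.3]{HMP}. A non-rigorous argument of Pete suggests $\exp(-t^{2/3+o(1)})$; see \cite{Pete}. We know of no published improvement on the two rigorous bounds.

We determine the logarithm of this probability up to universal factors, as a function of the time, the mesh and the shape of the domain together.

\subsection{Exiting a crossing event}

A {\bf quad} $\Quad$ is a closed polygon whose boundary is divided into four arcs: left, bottom, right and top. Let $\CC$ be the event that an open path in $\Quad$ joins left to right. Define
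\begin{equation}\label{e.M}
\M=\M(\Quad):=\inf\Big\{\int_\Quad|\nabla u|^{3/2}:\ u\in C^1(\R^2),\ u\le 0\text{ on the bottom},\ u\ge 1\text{ on the top}\Big\}.
\end{equation}
For a rectangle of width $a$ and height $b$, we have $\M=ab^{-1/2}$.

\begin{theorem}\label{t.main}
There are universal constants $0<c<C<\infty$ with the following property. For every quad there is a $t_0$ such that, for all $n,t\ge t_0$,
$$
c\ \le\ \frac{-\log\P\big[\omega_s\in\CC\ \ \forall s\in[0,t]\big]}{\M\,\big(t^{2/3}+t\,n^{-1/4}\big)\,\big(\log\min\{t,n\}\big)^{3/2}}\ \le\ C .
$$
\end{theorem}

Thus the answer in the scaling limit is $\exp\big(-\Theta(t^{2/3}(\log t)^{3/2})\big)$; see Corollary~\ref{c.limit}. On the lattice, the decay turns exponential at $t\approx n^{3/4}$, when a positive fraction of the sites have been updated.

\medskip\noindent{\bf Remark.} A stationary Gaussian process with covariance $t^{-2/3}$ stays positive on $[0,t]$ with probability $\exp(-\Theta(t^{2/3}\log t))$ \cite{DM}. So the pairwise correlations alone predict the wrong power of the logarithm.

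\medskip\noindent{\bf Motivation.} The following heuristic explains the formula. Making the process imitate near-critical percolation with parameter $\frac12+\lambda(x)n^{-3/4}$ throughout $[0,t]$ costs entropy of order $t^{2/3}\int\lambda^2$. The inverse correlation length is then $\rho=\lambda^{4/3}$, and a closed path near a curve $\gamma$ appears with probability $\exp(-\Theta(\int_\gamma\rho))$. To suppress such paths for time $t$, every curve from top to bottom needs $\rho$-length of order $\log t$. The least value of $\int\lambda^2=\int\rho^{3/2}$ under this constraint is of order $\M(\log t)^{3/2}$.

\subsection{Crossing at most times, and the entropy this requires}

Let $F_t$ be the fraction of $[0,t]$ during which $\CC$ fails. Write $\Ent(\nu\,|\,\P)$ for relative entropy.

\begin{theorem}\label{t.ent}
There are universal constants $0<c<C<\infty$ with the following property. For every quad there is a $t_0$ such that, whenever $t_0\le t\le n^{3/4}$ and $0\le\eps\le 1/t_0$, the quantity
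$$
\mathcal I:=\M\,t^{2/3}\Big(\log\frac1{\eps+1/t}\Big)^{3/2}
$$
satisfies:
\begin{enumerate}
\item[(a)] $\P[F_t\le\eps]\ge e^{-C\mathcal I}$;
\item[(b)] every law $\nu$ on trajectories with $\int F_t\,d\nu\le\eps$ has $\Ent(\nu\,|\,\P)\ge c\,\mathcal I$. In particular, $\P[F_t\le\eps]\le e^{-c\mathcal I}$.
\end{enumerate}
\end{theorem}

The last assertion follows by taking $\nu=\P[\,\cdot\,|\,F_t\le\eps]$. Theorem~\ref{t.main} is deduced from Theorem~\ref{t.ent} in Section~\ref{s.app}.

\medskip\noindent{\bf Methods.} Part (a) comes from a differential inequality. It combines the level-one inequality (see \cite{Tal}) with a comparison between the influence of a block and its correlation with circuits. A related comparison appears in Garban's appendix to \cite{SS}.

For part (b), we use Marton's coupling \cite{Marton} to write $\nu$ as the stationary process with some defective blocks. Recent changes to the dynamics are assigned large blocks, and old changes small ones. We then show that the defects rarely destroy a closed circuit. Hierarchies of annuli around defects are familiar from \cite{GPS10,GPS18,KMS}. Here, however, the defects depend on the configuration, and they may cluster in any way that their entropy allows. An isolated defect needs four arms in order to matter. For a cluster of defects we can only guarantee three arms. This suffices because the three-arm exponent $2/3$ exceeds the exponent $1/2$ which governs the entropy.

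\section{Proofs}

\subsection{Tools from planar percolation}

In this section the mesh is $1$, the quad is $n\Quad$, the clocks have rate $1$, and the time horizon is
$$\tau:=t\,n^{-3/4}\le1 .$$
Constants are universal unless stated otherwise, and $t_0$ is as large as needed in terms of $\Quad$. We use the supremum norm, set $B(z,r)=z+[-r,r]^2$, and ignore rounding to the lattice.

Let $A_4(z;u,v)$ be the event that four arms of alternating colours cross $B(z,v)\setminus B(z,u)$. Let $A_3(z;u,v)$ be the event that two disjoint closed arms and one open arm cross it. Both are sure events if $v\le u$. Put $T_sf(\omega)=\E[f(\omega_s)\,|\,\omega_0=\omega]$. We use the following known facts.

\medskip\noindent{\bf Arm probabilities} (\cite{SW,DGLZ}, with quasi-multiplicativity). For $10\le u\le v$,
\begin{equation}\label{e.arms}
\P[A_4(z;u,v)]\asymp(u/v)^{5/4},\qquad \P[A_3(z;u,v)]\asymp(u/v)^{2/3}.
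\end{equation}

\noindent{\bf Near-critical estimates} \cite{Kesten,Nolin,Werner}. Consider a product measure. Suppose that its parameters near $x$ are within $O(r^{-3/4})$ of $1/2$. Then the RSW bounds hold at scale $r$. Four alternating arms from the site $x$ to distance $r$ have probability $O(r^{-5/4})$, and the expected number of sites pivotal for this event is $O(r^{3/4}\,r^{-5/4})$. Suppose instead that the parameters are at least $\frac12+\frac18r^{-3/4}$. Then a closed path from $B(x,r)$ to distance $Kr$ has probability at most $Ce^{-cK}$.

\medskip\noindent{\bf Positive association} \cite{Harris}. Increasing events of the whole trajectory are positively correlated.

\medskip\noindent{\bf Decorrelation.} Let $s\le1$ and $u\ge s^{-4/3}$. By \cite[Theorem 1.4]{TV},
\begin{equation}\label{e.TV}
\E\big[(T_s\1_{A_4(z;u,v)})^2\big]\le C(u/v)^{5/2}.
\end{equation}
If $A$ is the crossing event of a rectangle of size $u$ and fixed shape, then
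\begin{equation}\label{e.rect}
\Var[T_s\1_A]\le C\,(s^{-4/3}/u)^{1/2};
\end{equation}
see \cite{GPS10} and the proof of \cite[Corollary 4.1]{HMP}. Finally, for fixed $\Lambda$ and $j\in\{3,4\}$,
\begin{equation}\label{e.mix}
\Var\big[T_s\1_{A_j(z;u,\Lambda u)}\big]\to0\qquad\text{as }u\,s^{4/3}\to\infty .
\end{equation}
Indeed, these events are approximated in probability by Boolean functions of finitely many quad crossings \cite[Lemma 2.9]{GPS13}, and such functions decorrelate on the time scale $u^{-3/4}$; see \cite{GPS10} and \cite[Section 6.2]{GHSS}.

It follows that, for every integer $i\ge1$ and every $\eta>0$,
\begin{equation}\label{e.high}
\E\big[(T_s\1_{A_4(z;u,v)})^i\big]\le C_{i,\eta}\,(u/v)^{5i/4-\eta}.
\end{equation}
To see this, cut the annulus into annuli of a large fixed ratio $\Lambda$. Their conditional four-arm probabilities are independent. By (\ref{e.arms}) and (\ref{e.mix}), all but boundedly many of them have $i$th moment at most $2C^i\Lambda^{-5i/4}$, which is at most $\Lambda^{-5i/4+\eta}$ for large $\Lambda$.

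\subsection{Keeping the crossing}

\begin{proof}[Proof of Theorem~\ref{t.ent}(a)]
Choose $u$ as in (\ref{e.M}) and $\eta>0$ so that $\rho:=|\nabla u|+\eta$ has $\int_\Qu\rho^{3/2}\le2\M$. Put
$$m=C_1\log\frac1{\eps+1/t},\qquad r_x=\frac{n}{m\,\rho(x/n)},\qquad \delta_x=r_x^{-3/4},$$
where $C_1$ is a large constant. For $\theta\in[0,1]$, let $S$ contain each site $x$ independently with probability $\theta\delta_x$, and keep the sites of $S$ open at all times. Let $E$ be the event that the modified process fails to cross for at most an $\eps$ fraction of $[0,\tau]$. Set $\varphi(\theta)=\P[E]$. We need a lower bound on $\varphi(0)$.

\medskip\noindent{\bf Step 1: $\varphi(1)\ge1/2$.} Cover $[0,\tau]$ by at most $2t$ intervals of length $n^{-3/4}$. The sites open throughout a given interval form a product measure with parameters at least $\frac12+\frac14\delta_x$. If they contain no crossing, then the other sites contain a path from top to bottom.

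Cut this path at its successive exits from balls $B(x,Kr_x)$, where $K$ is a large constant. Each piece changes $u(\cdot/n)$ by at most $CK/m$, so there are at least $cm/K$ pieces. Record the starting point of each piece up to a box of side about $r_x$. There are $O_{\Quad}(m^2)$ choices for the first box, and $CK^2$ for each later one. By the BK inequality, such a path has probability at most
$$O_\Quad(m^2)\,(CK^2e^{-cK})^{cm/K}\le e^{-c'm}.$$
If $C_1$ is large, the expected number of intervals with such a path is at most $(\eps t+1)/4$. By Markov's inequality, with probability at least $1/2$ there are at most $\eps t$ of them.

\medskip\noindent{\bf Step 2: a differential inequality.} Let $\ell=\tau^{-4/3}=nt^{-4/3}$. Partition the sites on which $\CC$ depends by a Whitney decomposition truncated at size $\ell$. Each block $B$ is of one of two kinds.
\begin{itemize}
\item It is a square of side $\ell_B\ge10$, comparable to $\min\{\ell,\mathrm{dist}(B,\partial(n\Quad))\}$, whose concentric enlargement $7B$ lies in $n\Quad$.
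\item It is a single site at which this minimum is bounded. In this case put $\ell_B=1$.
\end{itemize}

Let $B$ be a square. Let $E^+$ and $E^-$ be the event $E$ for the process in which $3B$ is kept open, respectively closed. Suppose that membership of $x\in B$ in $S$ is pivotal for $E$. Then $E^+\setminus E^-$ occurs, and this depends only on the sites outside $3B$. Moreover, at some time in $[0,\tau]$ there are four arms from $x$ to distance $\ell_B$, and this depends only on the sites inside $3B$. Both $\tau$ and $\delta_x$ are $O(\ell_B^{-3/4})$. Hence the probability of these four arms at time $0$, plus the expected number of times that they appear later, is $O(\ell_B^{-5/4})$. Therefore
$$\sum_{x\in B}\delta_x\,\P[x\text{ is pivotal}]\le C\,b_B\,\big(\P[E^+]-\P[E^-]\big),\qquad b_B:=\ell_B^{3/4}\max_{x\in B}\delta_x .$$

Let $O_B^+$ be the event that $5B\setminus3B$ contains a circuit which is open throughout $[0,\tau]$ in the modified process. Define $O_B^-$ in the same way with a closed circuit. Both have probability at least $c$, by near-critical RSW. On $O_B^\pm$ the inside of the circuit is irrelevant, so $E$ coincides with $E^\pm$. Positive association gives
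$$\P[E\,|\,O_B^+]\ge\P[E^+],\qquad \P[E\,|\,O_B^-]\le\P[E^-].$$
Thus $\P[E^+]-\P[E^-]\le\E[\1_E\,g_B]$, where
$$g_B:=\frac{\1_{O_B^+}}{\P[O_B^+]}-\frac{\1_{O_B^-}}{\P[O_B^-]}$$
is bounded and centred. For a single site the same estimates hold, with the site itself in place of $3B$ and of the circuits.

Each $g_B$ is independent of all but boundedly many others, in the sense of depending on disjoint sites. By Hoeffding's lemma and H\"older's inequality, $G:=\sum_Bb_Bg_B$ satisfies $\E e^{\beta G}\le e^{C\beta^2V}$ for all $\beta>0$, where $V=\sum_Bb_B^2$. Jensen's inequality then gives $\beta\,\E[G\,|\,E]\le\log(1/\varphi)+C\beta^2V$. Optimizing over $\beta$ and using Russo's formula, we find
$$\varphi'\le C\,\E[\1_EG]\le C\varphi\sqrt{V\log(1/\varphi)} .$$
Integration yields $\sqrt{-\log\varphi(0)}\le\sqrt{\log2}+C\sqrt V$.

The blocks of side comparable to $\ell$ contribute at most
$$C\ell^{-1/2}n^{1/2}m^{3/2}\int_\Qu\rho^{3/2}\le C\M\,t^{2/3}m^{3/2}$$
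to $V$. For each smaller dyadic size $d$ there are $O_\Quad(n/d)$ blocks. Together they contribute $O_\Quad(m^{3/2}(\ell/n)^{1/2})$, which is negligible. Hence $V\le C\mathcal I$.
\end{proof}

\subsection{Laws of small entropy as defects}\label{ss.couple}

The rest of this section proves Theorem~\ref{t.ent}(b). Let $m=c_1\log(1/(\eps+1/t))$. We assume that $\int F_t\,d\nu\le\eps$ and
\begin{equation}\label{e.H}
\Ent(\nu\,|\,\P)\le H:=\kappa\,\M\,t^{2/3}m^{3/2},
\end{equation}
and derive a contradiction for small universal constants $c_1$ and $\kappa$.

We work in a finite box of sites which contains a large neighbourhood of $n\Quad$. The {\bf noise} consists of the initial states, the clock rings in $[0,\tau]$, and their coins. We regard $\nu$ as a law on the noise with the same density.

Let $L$ be a large power of $2$, to be fixed in (\ref{e.X}). For $k\ge0$ set
$$R_k=10\,\tau^{-4/3}L^k,\qquad s_k=R_k^{-3/4}.$$
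Let $J$ be the largest index with $R_J\le tR_0$. Then
\begin{equation}\label{e.scales}
(n/R_0)^{1/2}\asymp t^{2/3},\qquad R_J\asymp nt^{-1/3},\qquad s_J\asymp\tau t^{-3/4}.
\end{equation}
A {\bf block} of level $k$ is a square of the grid $R_k\Z^2$.

Fix $T\in[\tau/2,\tau]$. Period $0$ consists of the initial states and the time interval $[0,T-s_0]$. For $1\le k\le J$, period $k$ is $(T-s_{k-1},T-s_k]$. The {\bf final period} is $(T-s_J,T]$. A {\bf cell} $e$ of level $k\le J$ is a block of level $k$ together with period $k$. We write $z_e$ for the centre of its block. Under $\P$, the noises in different cells are independent. Order the cells by increasing level, and arbitrarily within each level.

Let $\zeta$ be a noise with law $\nu$. Let $f_e$ be the density, with respect to $\P$, of the conditional law of $\zeta_e$ given the earlier cells. Let $h_e$ be the mean relative entropy of this conditional law. Define $h_{\rm fin}$ in the same way for the whole final period. For $\Lambda\subset\R^2$ put
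$$\h(\Lambda)=\sum_{e:\,z_e\in\Lambda}w_eh_e,\qquad\text{where }w_e=L^{2k/3}\text{ for $e$ of level }k.$$

By the chain rule, the entropy of a period is an increment of a non-decreasing function of time bounded by $H$. Averaged over $T\in[\tau/2,\tau]$, the entropy of period $k\ge1$ is therefore at most $2Hs_{k-1}/\tau\le CHL^{-3k/4}$. Likewise the average of $h_{\rm fin}$ is at most $2Hs_J/\tau$. Since $2/3<3/4$, Markov's inequality lets us fix $T$ such that
\begin{equation}\label{e.T}
\h(\R^2)\le CH,\qquad h_{\rm fin}\le CHt^{-3/4},\qquad \nu[\omega_T\notin\CC]\le8\eps .
\end{equation}

We now build a second noise $\xi$, following Marton. Given $\zeta$, declare each cell $e$ a {\bf defect} independently, with probability
$$\pi_e=\big(1-1/f_e(\zeta_e)\big)_+ .$$
If $e$ is not a defect, set $\xi_e=\zeta_e$. If it is, sample $\xi_e$ independently with $\P$-density proportional to $(1-f_e)_+$. In the final period, let $\xi$ be fresh independent noise.

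Let $D$ be the set of defects, and let $\omega$ be the configuration produced by $\xi$ at time $T$. From now on $\P$ and $\E$ also refer to this coupling. Let $\Y$ be generated by the noise $\zeta$ in all cells. Let $\G_k$ be generated by $\zeta_e$, $\xi_e$ and $\1_{e\in D}$ for the cells of level at most $k$; thus $\G_k=\G_J$ for $k\ge J$. The coupling has three properties.

\begin{enumerate}
\item[(C1)] Each $\xi_e$ has the unbiased law and is independent of everything in earlier cells. So, given $\G_k$, the configuration $\omega$ is obtained by running the dynamics for time $s_{\min\{k,J\}}$ from a $\G_k$-measurable critical configuration. In particular, its sites are conditionally independent.
\item[(C2)] Given $\Y$, the pairs $(\xi_e,\1_{e\in D})$ and the final noise of $\xi$ are independent, and $e\in D$ with probability $\pi_e$.
\item[(C3)] $\E[\pi_e^2]\le2h_e$. This holds because $(f-1)_+^2/f\le2(f\log f-f+1)$ for all $f>0$.
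\end{enumerate}

Let $\widetilde\omega$ be the configuration at time $T$ obtained from $\zeta$ in the cells and from $\xi$ in the final period. It agrees with $\omega$ outside the blocks of the defects. By Pinsker's inequality and (\ref{e.T}), its law is within total variation distance $t^{-1/25}$ of the law of $\omega_T$ under $\nu$. Hence
\begin{equation}\label{e.hyb}
\P[\widetilde\omega\notin\CC]\le8\eps+t^{-1/25}.
\end{equation}

We will contradict (\ref{e.hyb}) with the help of the following local estimate.

\begin{proposition}\label{p.local}
There is a constant $c_0>0$ such that the following holds for $z_0\in\R^2$ and $\varrho\ge100R_J$. Call the annulus $\AA=B(z_0,4\varrho)\setminus B(z_0,\varrho)$ {\bf bad} if
$$\P[\widetilde\omega\text{ has a closed circuit in }\AA\text{ around }z_0\,|\,\Y]<c_0 .$$
Then, with $\lambda^2:=(R_0/\varrho)^{1/2}\,\h(B(z_0,10\varrho))$,
$$\P[\AA\text{ is bad}]\le C\lambda^{1.8}+C(R_J/\varrho)^{1/2}.$$
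\end{proposition}

\subsection{How defects can destroy a closed circuit}

This subsection is deterministic. A cell $e$ of level $j\le k$ is {\bf $k$-pivotal} if $\omega\in A_4(z_e;200R_j,R_k)$. This is automatic for $j=k$. A block $Q$ of level $k\ge1$, with centre $z_Q$, is a {\bf seed} if there are two $(k-1)$-pivotal defects whose centres lie in $B(z_Q,20R_k)$ and are more than $10R_{k-1}$ apart.

To follow a seed through larger scales, we use three-arm events with one permitted gap. Put
$$X_k(z)=\frac8L\sum_{g,a}g\ \1_{A_3(z;\,64R_k,\,\min\{g,a\}R_k)}\ \1_{A_3(z;\,4aR_k,\,gR_k)},$$
where $g$ and $a$ range over the powers of $2$ in $[64,L]$. This variable depends only on $\omega$ in $B(z,R_{k+1})\setminus B(z,64R_k)$. By (\ref{e.arms}), its mean is at most $CL^{-2/3}\log L$. We fix $L\ge2^{12}$ so that
\begin{equation}\label{e.X}
\E X_k(z)\le L^{-0.62}.
\end{equation}
Define the {\bf mass} near $x$ at level $k$ by
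$$\Sigma_k(x)=\sum_{j=1}^k\ \sum_{\substack{Q\text{ a seed of level }j\\ z_Q\in B(x,20R_k)}}\ \prod_{i=j}^{k-1}X_i(z_Q).$$

\begin{lemma}\label{l.det}
Let $K$ be the largest index with $40R_K\le\varrho$. Suppose that $\omega$ has a closed circuit around $z_0$ in $B(z_0,3\varrho)\setminus B(z_0,2\varrho)$, but $\widetilde\omega$ has none in $\AA$. Then there is an $x\in B(z_0,3\varrho)$ such that either $\Sigma_K(x)\ge1$, or some $K$-pivotal defect has its centre in $B(x,21R_K)$.
\end{lemma}

\begin{proof}
Let $W\subset D$ be a minimal set such that opening its blocks in $\omega$ creates an open path $\gamma$ across $\AA$. Let $\PP$ be the set of sites of $\gamma$ which are closed in $\omega$. Assign to each $x\in\PP$ a cell $e(x)\in W$ whose block contains $x$, and call its level the level of $x$.

By minimality, for each $e\in W$ there is a circuit $\sigma_e$ in $\AA$ around $z_0$ which is closed in $\omega$ and avoids the other blocks of $W$. It meets $\gamma$, and does so only in the block of $e$. Consider an annulus whose hole contains this block and whose outer square lies in $\AA$. The circuit $\sigma_e$ provides two disjoint closed arms across it. If the annulus contains no point of $\PP$, then $\gamma$ also provides an open arm on each side of $\sigma_e$, so there are four alternating arms.

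We prove the following claim by induction on $k$.

\medskip\noindent{\bf Claim.} {\it Let $x\in\PP$. Suppose that $B(x,20R_k)\subset\AA$ and that all points of $\PP$ in this ball have level at most $k$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $\Sigma_k(x)\ge1$;
\item[(ii)] $\PP\cap B(x,20R_k)$ contains a point of level $k$;
\item[(iii)] some $e\in W$ of level $j<k$ satisfies $\PP\cap B(x,14R_k)\subset B(z_e,200R_j)$.
\end{enumerate}}

In case (ii), there is a $k$-pivotal defect with centre within $21R_k$ of $x$. In case (iii), the cell $e$ is $k$-pivotal by the previous paragraph, and its centre is within $R_k$ of $x$. So the lemma follows from the claim with $k=K\ge J$, applied to a point where $\gamma$ meets the given closed circuit.

For $k=0$, case (ii) holds. For the step from $k$ to $k+1$, write $R=R_k$ and $R'=LR$. We may assume that (ii) fails at level $k+1$. Then the claim at level $k$ applies to every $y\in\PP\cap B(x,18R')$. Call such a point {\bf heavy} if $\Sigma_k(y)\ge1$, and {\bf light} otherwise. For each light point $y$, choose a $k$-pivotal defect with centre within $21R$ of $y$. If (ii) fails at $y$, choose the defect given by (iii).

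If two of the chosen centres are more than $10R$ apart, then the block of level $k+1$ containing $x$ is a seed, and (i) holds. So we may assume that all light points lie in one ball $B^*$ of radius $31R$. There are two cases.

\medskip\noindent{\bf Case 1: some heavy point $y_1$ lies in $B(x,16R')$.} Let $\gamma'$ be the part of $\gamma$ from $y_1$ until it first reaches distance $R'$ from $y_1$. Given $y_i$, let $\gamma_i$ be the part of $\gamma'$ from its last visit to $B(y_i,41R)$ until the next heavy point, which we call $y_{i+1}$. If there is no further heavy point, let $\gamma_i$ run to the end of $\gamma'$, and stop. Let $g_i\ge41$ be the least number with $\gamma_i\subset B(y_i,g_iR)$. Then $g_i\le3L$ and $\sum_ig_i\ge L$. Also, the balls $B(y_i,20R)$ are disjoint.

We check that
\begin{equation}\label{e.gain}
X_k(z)\ge g_i/L\qquad\text{for all }z\in B(y_i,20R).
\end{equation}
If $g_i\le2048$, this follows from the term $g=256$, $a=64$, for which both events are sure. Otherwise, let $g$ be the largest power of $2$ with $g\le\min\{L,g_i-21\}$, so that $g\ge g_i/8$. The path $\gamma_i$ crosses $B(z,gR)\setminus B(z,64R)$, and its interior sites outside $B^*$ are open in $\omega$. The circuit $\sigma_{e(y_i)}$ gives two disjoint closed arms across this annulus.

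Let $dR$ be the distance from $z$ to the centre of $B^*$. Let $a$ be the largest power of $2$ in $[64,L]$ with $a\le d-32$, or $a=64$ if there is none. Each of the two annuli in the term $(g,a)$ of $X_k(z)$ is then empty or disjoint from $B^*$. So this term equals $8g/L$, which proves (\ref{e.gain}).

The seeds counted in the masses $\Sigma_k(y_i)$ are distinct, and their centres lie in $B(x,20R')$. Therefore
$$\Sigma_{k+1}(x)\ge\sum_i\frac{g_i}L\,\Sigma_k(y_i)\ge1 ,$$
and (i) holds.

\medskip\noindent{\bf Case 2: all points of $\PP\cap B(x,16R')$ are light.} They all lie in $B^*$, and $x$ is one of them. If one of them has level $k$, then its cell gives (iii) at level $k+1$.

Otherwise, (ii) fails at level $k$ at each of these points, so each is within $R$ of its chosen centre. These centres are within $10R$ of each other, so all the points lie in $B(x,12R)$. Hence the cell which gives (iii) at $x$ for level $k$ also gives it for level $k+1$.
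\end{proof}

\subsection{The probability of destroying a closed circuit}

We first estimate the probability of seeing one pivotal defect. For a cell $e$ of level $j\le k$, let $I_e$ be the indicator that $e$ is $k$-pivotal, and let $a_e=\E[I_e\,|\,\G_j]$.

\begin{lemma}\label{l.mom}
For $j\le k$ and $z\in\R^2$, let $U_j=\sum a_eI_e$, summed over the cells of level $j$ with $z_e\in B(z,R_k)$. For every integer $q\ge1$,
$$\|U_j\|_q\le C_q(R_j/R_k)^{1/2}.$$
\end{lemma}

\begin{proof}
Measure lengths in units of $R_j$, and put $N=R_k/R_j$. Fix cells $e_1,\dots,e_q$, not necessarily distinct. Let $d_1,\dots,d_{q-1}$ be the edge lengths of a minimal spanning tree on their centres, truncated to lie in $[1,N]$.

The pairwise distances between the centres cut $[1,N]$ into at most $q^2$ intervals. Consider one such interval $(\alpha,\beta)$ with $\beta\ge1000\alpha$. Being within distance $\alpha$ is an equivalence relation on the centres, and it has $1+\#\{i:d_i>\alpha\}$ classes. Around one member of each class, draw the annulus with radii $300\alpha$ and $\beta/3$. The annuli obtained in this way from all the intervals are disjoint. If $I_{e_i}=1$, then every annulus drawn for a class containing $e_i$ is crossed by four arms.

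For such an annulus $A$, let $p_A$ be its four-arm probability given $\G_j$, and let $n_A$ be the size of its class. By (C1),
$$\E\prod_{i=1}^qa_{e_i}I_{e_i}\le\prod_A\E\big[p_A^{\,1+n_A}\big].$$
We use (\ref{e.TV}) when $n_A=1$, and (\ref{e.high}) with $\eta=1/(4q)$ when $n_A\ge2$. The second case arises only at scales above $\min_id_i$. The omitted short intervals cost a bounded factor. Thus the product is at most
$$C_q\,N^{-5q/4}\,N^{-5/4}\prod_{i=1}^{q-1}d_i^{-5/4}(N/d_i)^{1/4}.$$

There are boundedly many labelled trees on $q$ vertices. The first centre has $O(N^2)$ possible positions. Summing $d^{-5/4}(N/d)^{1/4}$ over the displacement along an edge gives $O(N^{3/4})$. Hence $\E U_j^q\le C_qN^{-5q/4}N^{3q/4}=C_qN^{-q/2}$.
\end{proof}

Let $V_k(z)$ be the event that some $k$-pivotal defect has its centre in $B(z,R_k)$. Let $\HH_k$ be generated by $\Y$ and by the noise $\xi$ in the cells of level greater than $k$ and in the final period.

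\begin{lemma}\label{l.one}
For all $A\ge1$ and every integer $q\ge1$,
$$\E\big[\P[V_k(z)\,|\,\HH_k]^2\big]\le2A\,(R_0/R_k)^{1/2}\,\h(B(z,R_k))+C_qA^{-q}.$$
\end{lemma}

\begin{proof}
All sums below are over the cells of level at most $k$ with centre in $B(z,R_k)$. The indicator $I_e$ does not depend on $\xi_e$, because the annulus defining it avoids the block of $e$. By (C2) and Cauchy--Schwarz,
$$\P[V_k(z)\,|\,\HH_k]^2\le\E\Big[\sum\pi_eI_e\,\Big|\,\HH_k\Big]^2\le\E[Y\,|\,\HH_k]\ \E[U\,|\,\HH_k],$$
where
$$Y=\sum w_e\,\pi_e^2\,I_e/a_e,\qquad U=\sum w_e^{-1}a_eI_e .$$
For $e$ of level $j$, the variable $\pi_e$ is $\G_j$-measurable. So (C3) gives $\E Y\le2\h(B(z,R_k))$. By Lemma~\ref{l.mom},
$$\|U\|_q\le C_q\sum_{j\le k}L^{-2j/3}(R_j/R_k)^{1/2}\le C_q(R_0/R_k)^{1/2}.$$
Thus $\E[U\,|\,\HH_k]>A(R_0/R_k)^{1/2}$ with probability at most $C_qA^{-q}$. On this event we bound the conditional probability of $V_k(z)$ by $1$. Off it, we use the bound on $\E Y$.
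\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.local}]
We may assume that $0<\lambda\le1$; the case $\lambda=0$ follows by letting $A\to\infty$ below. Take $q=300$, $A=\lambda^{-0.1}$ and $N_k=R_K/R_k$. Let $Q$ range over the blocks of levels $1\le k\le K$ with centre in $B(z_0,4\varrho)$. There are $O(N_k^2)$ of them at level $k$. For $Q$ of level $k$, put $Z_Q=\prod_{i=k}^{K-1}X_i(z_Q)$. Then
$$\Sigma:=\sum_Q\1_{\{Q\text{ is a seed}\}}\,Z_Q$$
bounds $\Sigma_K(x)$ for every $x\in B(z_0,3\varrho)$.

\medskip\noindent{\bf The number of seeds.} If $Q$ is a seed of level $k$, then $V_{k-1}(z)\cap V_{k-1}(z')$ occurs for two points $z,z'\in R_{k-1}\Z^2\cap B(z_Q,21R_k)$ which are more than $8R_{k-1}$ apart. Given $\HH_{k-1}$, these two events depend on disjoint sets of cells, so they are independent by (C2). There are boundedly many such pairs. Apply Lemma~\ref{l.one} with $AN_k^{0.01}$ in place of $A$, and sum over the blocks of level $k$:
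\begin{equation}\label{e.seeds}
\sum_{Q\text{ of level }k}\P[Q\text{ is a seed}]\le CA\,N_k^{0.51}\lambda^2+CA^{-q}.
\end{equation}

\noindent{\bf Their mass.} Let $Q$ have level $k$. By (C1),
$$\overline Z_Q:=\E[Z_Q\,|\,\G_{k-1}]=\prod_{i=k}^{K-1}\E[X_i(z_Q)\,|\,\G_{k-1}],$$
and the factors are independent and bounded. By (\ref{e.mix}) and (\ref{e.X}), all but boundedly many of them have $L^q$ norm at most $L^{-0.6}$. So $\|\overline Z_Q\|_q\le CN_k^{-0.6}$. A union bound shows that, outside an event of probability
$$C\sum_kN_k^{2-0.05q}A^{-q}\le CA^{-q},$$
we have $\overline Z_Q\le AN_k^{-0.55}$ for all $k$ and all $Q$ of level $k$.

Whether $Q$ is a seed is determined by $\G_{k-1}$ and by $\omega$ in $B(z_Q,21R_k)$. The variable $Z_Q$ depends only on $\omega$ outside $B(z_Q,64R_k)$. So they are independent given $\G_{k-1}$. Apply Markov's inequality to the part of $\Sigma$ coming from the blocks with $\overline Z_Q\le AN_k^{-0.55}$, and use (\ref{e.seeds}). This gives
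\begin{equation}\label{e.mass}
\P[\Sigma\ge1]\le CA^{-q}+C\sum_kAN_k^{-0.55}\big(AN_k^{0.51}\lambda^2+A^{-q}\big)\le C\lambda^{1.8}.
\end{equation}

\noindent{\bf Conclusion.} Let $O$ be the event that $\omega$ has a closed circuit around $z_0$ in $B(z_0,3\varrho)\setminus B(z_0,2\varrho)$. It is implied by closed crossings of four rectangles. By RSW, (\ref{e.rect}), and the Harris inequality given $\G_J$, we have $\P[O\,|\,\G_J]\ge6c_0$ outside an event of probability $C(R_J/\varrho)^{1/2}$, for a suitable $c_0>0$. By Markov's inequality, $\P[O\,|\,\Y]\ge3c_0$ outside an event whose probability is at most twice as large.

Lemma~\ref{l.det} shows that the conditional probability in the statement is at least
$$\P[O\,|\,\Y]-\P[\Sigma\ge1\,|\,\Y]-\sum_z\P[V_K(z)\,|\,\Y],$$
where $z$ ranges over the boundedly many points of $R_K\Z^2\cap B(z_0,4\varrho)$. By (\ref{e.mass}), the second term exceeds $c_0$ with probability at most $C\lambda^{1.8}$. Since $\Y\subset\HH_K$, Lemma~\ref{l.one} bounds the second moment of the last sum by $C(A\lambda^2+A^{-q})\le C\lambda^{1.8}$. Chebyshev's inequality finishes the proof.
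\end{proof}

\subsection{Finding a cheap closed cut}

\begin{proof}[Proof of Theorem~\ref{t.ent}(b)]
We use the standard duality between the exponents $3/2$ and $3$. Let $u$ be the minimizer of (\ref{e.M}) in $W^{1,3/2}(\Quad)$. Its current $|\nabla u|^{-1/2}\nabla u$ is divergence-free, has no flux through the left and right sides, and has total flux $\M$. Dividing its stream function by $\M$ gives a function which is $0$ on the left and $1$ on the right, and whose gradient has cubic integral $\M^{-2}$. By approximation, we can fix $v\in C^1(\R^2)$ and $\eta>0$ such that $v\le0$ on the left, $v\ge1$ on the right, and
$$g:=|\nabla v|+\eta\qquad\text{satisfies}\qquad I:=\int_\Quad g^3\le2\M^{-2}.$$
Let $\sigma$ be uniform on $[0,1]$, independent of everything else, and let
$$\Gamma=\{x\in n\Quad:\ v(x/n)=\sigma\}.$$
Every left-right crossing meets $\Gamma$.

Cover $n\Quad$ by the maximal dyadic squares $S$ which meet it and whose side satisfies $\varrho_S\le nI/(m\,g_S^2)$, where $g_S=\sup_Sg(\cdot/n)$. Since $m$ is large in terms of $\Quad$, the two sides of this inequality are comparable, and the $30$-fold enlargements of these squares have bounded overlap. Put $\mu_S=g_S\varrho_S/n$. Then
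\begin{equation}\label{e.mu}
\sum_S\mu_S\asymp\frac m{I}\sum_Sg_S^3\,\frac{\varrho_S^2}{n^2}\asymp m,\qquad \mu_S\,\varrho_S^{-1/2}\asymp\Big(\frac I{mn}\Big)^{1/2}.
\end{equation}

The $4^i$ dyadic subsquares of $S$ of side $2^{-i}\varrho_S$ are said to be of {\bf generation} $i$. Each meets $\Gamma$ with probability at most $C\mu_S2^{-i}$. We consider generations $0\le i\le i_*:=\lceil3\log_2m\rceil$. Call a square with centre $z_0$ and side $\varrho$ bad if the corresponding annulus in Proposition~\ref{p.local} is bad, and good otherwise. As $m\le\log t$, (\ref{e.scales}) gives $(R_J/\varrho)^{1/2}\le t^{-1/7}$ for all these squares.

Give each square of generation $i$ in $S$ the weight $\mu_S4^{-i}/\sum_{S'}\mu_{S'}$. These weights sum to $1$. By (\ref{e.mu}), (\ref{e.T}), (\ref{e.H}) and (\ref{e.scales}), the weighted mean of $\lambda^2$ over generation $i$ is at most
$$\frac Cm\,4^{-i}\sum_S\mu_S\Big(\frac{2^iR_0}{\varrho_S}\Big)^{1/2}\h(30S)\ \le\ C\,2^{-3i/2}\,m^{-3/2}I^{1/2}(R_0/n)^{1/2}H\ \le\ C\kappa\,2^{-3i/2}.$$
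By Proposition~\ref{p.local} and Jensen's inequality, the expected number of bad squares of generation $i$ which meet $\Gamma$ is at most
\begin{equation}\label{e.count}
Cm\,2^i\Big[\big(\kappa\,2^{-3i/2}\big)^{0.9}+t^{-1/7}\Big]=C\kappa^{0.9}\,m\,2^{-0.35i}+Cm\,2^it^{-1/7}.
\end{equation}
The sum of (\ref{e.count}) over $i\le i_*$ is at most $Cm$. Its value at $i=i_*$ is at most $1/4$ if $\kappa$ is small and $t_0$ is large.

Start with the squares of generation $0$ which meet $\Gamma$; their expected number is at most $Cm$. Repeatedly replace each bad square by those of its four children which meet $\Gamma$. By the bounds just obtained, with probability at least $1/2$ this procedure stops by generation $i_*$ and covers $\Gamma$ by at most $C_2m$ good squares. Here $C_2$ is universal.

The cover is determined by $\Y$ and $\sigma$. Given these, $\widetilde\omega$ has independent sites. By the Harris inequality, with conditional probability at least $c_0^{C_2m}$, all the annuli of the cover contain closed circuits. Every point of $\Gamma$ is then surrounded by a closed circuit of diameter $O_\Quad(n/m)$. This is less than the distance between the left and right sides, so there is no open crossing. Comparing with (\ref{e.hyb}), we obtain
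$$\tfrac12\,c_0^{C_2m}\le\P[\widetilde\omega\notin\CC]\le8\eps+t^{-1/25}\le9\,(\eps+1/t)^{1/25}.$$
Recall that $m=c_1\log(1/(\eps+1/t))$. If $c_1$ is small and $t_0$ is large, this is false. Hence (\ref{e.H}) cannot hold.
\end{proof}

\section{Applications to long times and to the scaling limit}\label{s.app}

For dynamics with clocks of rate $1$, the {\bf principal Dirichlet eigenvalue} of the crossing event is
$$\Lambda_n=\min\Big\{\sum_x\E\,\Var_x(f):\ f=0\text{ off }\CC,\ \E f^2=1\Big\}.$$
Here $f$ is a function of the finitely many sites on which $\CC$ depends, and $\Var_x$ is the variance over the state of $x$. Equivalently, $\Lambda_n$ is the least possible mean Fourier degree of a function supported on crossing configurations. Hammond, Mossel and Pete \cite[Section 4]{HMP} observed that $n^{-3/4}\Lambda_n$, the spectral gap restricted to $\CC$ in our time units, is not bounded away from zero. We can now give its order.

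\begin{corollary}\label{c.eig}
For $n$ large in terms of $\Quad$, we have $\Lambda_n\asymp\M\,n^{1/2}(\log n)^{3/2}$, with universal constants.
\end{corollary}

\begin{proof}
Let $p(\tau)$ be the probability that $\CC$ holds throughout $[0,\tau]$, with clocks of rate $1$. The spectral theorem for the killed chain gives
$$p(\tau)\le e^{-\Lambda_n\tau},\qquad \lim_{\tau\to\infty}\tau^{-1}\log p(\tau)=-\Lambda_n .$$
Positive association gives $p(\tau+\tau')\ge p(\tau)p(\tau')$, as in \cite{HMP}. So $\Lambda_n\le-\log p(1)$. The upper bound now follows from Theorem~\ref{t.ent}(a), with $t=n^{3/4}$ and $\eps=0$.

For the lower bound, let $f\ge0$ be a minimizer. Let $\nu$ be the law on trajectories over $[0,1]$ with density
$$e^{\Lambda_n}f(\omega_0)f(\omega_1)\,\1_{\{\omega_s\in\CC\ \forall s\in[0,1]\}} .$$
Since $f$ is an eigenfunction of the killed chain, $\nu$ is a probability measure, and under it both $\omega_0$ and $\omega_1$ have density $f^2$. By the logarithmic Sobolev inequality on the cube \cite{Gross},
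$$\Ent(\nu\,|\,\P)=\Lambda_n+\E[f^2\log f^2]\le3\Lambda_n .$$
Under $\nu$ the crossing never fails, so Theorem~\ref{t.ent}(b) applies with $t=n^{3/4}$ and $\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
For $t\le n^{3/4}$, we have $tn^{-1/4}\le t^{2/3}$, and the result is Theorem~\ref{t.ent} with $\eps=0$. For $t\ge n^{3/4}$, we have $t^{2/3}\le tn^{-1/4}$ and $\log\min\{t,n\}\asymp\log n$. With $\tau=tn^{-3/4}$,
$$p(1)^{\lceil\tau\rceil}\le p(\tau)\le e^{-\Lambda_n\tau}.$$
The proof of Corollary~\ref{c.eig} shows that $-\log p(1)$ and $\Lambda_n$ are both of order $\M n^{1/2}(\log n)^{3/2}$.
\end{proof}

\begin{corollary}\label{c.limit}
In the scaling limit of dynamical percolation, for every quad and all large $t$,
$$\exp\big(-C\M\,t^{2/3}(\log t)^{3/2}\big)\le\P\big[\omega_s\in\CC\ \ \forall s\in[0,t]\big]\le\exp\big(-c\,\M\,t^{2/3}(\log t)^{3/2}\big),$$
with universal constants $c,C>0$.
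\end{corollary}

\begin{proof}
The time normalization of \cite{GPS18} differs from ours by a bounded factor, which affects only the constants. The finite-dimensional distributions of $\1_{\{\omega_s\in\CC\}}$ converge as $n\to\infty$ \cite{GPS18,SS}. So the lower bound of Theorem~\ref{t.main} holds for crossing at time $t$ and at all rational times in $[0,t]$. This implies crossing at all times, since the limit process is right-continuous and $\CC$ is closed in the quad-crossing topology.

The moments of $F_t$ also converge, so $F_t$ converges in law. The limiting probability of $\{F_t<1/t\}$ therefore obeys the upper bound of Theorem~\ref{t.ent} with $\eps=1/t$.
\end{proof}

The lower bound also confirms the expectation with which \cite{HMP} ends. Apply it, with the colours exchanged, to four rectangles surrounding the unit disc, and use positive association. With probability at least $\exp(-Ct^{2/3}(\log t)^{3/2})$, the disc is surrounded by a closed circuit throughout $[0,t]$. So, in the scaling limit, the first time at which the disc is connected to infinity has a tail heavier than any exponential. The corresponding time on the lattice has an exponential tail \cite{HMP}.

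Our proof does not identify the constant in the exponent. The heuristic in the introduction suggests the following refinement.

\begin{question}
In the scaling limit, is $-\log\P[\omega_s\in\CC\ \forall s\in[0,t]]$ asymptotic to $\kappa_*\,\M(\Quad)\,t^{2/3}(\log t)^{3/2}$ for a universal constant $\kappa_*$? Does the conditioned process look locally near-critical, with inverse correlation length proportional to $|\nabla u|\log t$, where $u$ is the $3/2$-harmonic minimizer in (\ref{e.M})?
\end{question}

\end{document}
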